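\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Criticality at the yield point]{A proof of criticality at the yield point for curvature-driven dislocation motion through random obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

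\begin{abstract}
We prove that a dislocation moving by curvature through a dilute Poisson array of obstacles, of arbitrary strength, yields by a continuous phase transition of percolation type. At the critical stress, the curves that block the motion satisfy scale-invariant box-crossing estimates. At this stress a straight dislocation is no longer pinned, but it has zero speed and sweeps a fractal set, while an expanding loop is arrested at a radius with power-law tails. The mean travel distance diverges as the critical stress is approached from below. Above the critical stress the speed is positive, and it tends to zero at the threshold.
\end{abstract}

\maketitle

\section{Introduction}

{\sl Yielding} of a crystal containing random obstacles is usually described as a critical phenomenon. The mean dislocation velocity is expected to vanish continuously,
\[
v\sim(\tau-\tau_c)^\beta ,
\]
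at a critical resolved shear stress $\tau_c$, and the dislocation is expected to have no characteristic length at that stress. In the line-tension theory of forest hardening this picture goes back to Kocks \cite{Kocks} and to Foreman and Makin \cite{FM}, in whose simulations the jumps of the dislocation grow without bound as $\tau_c$ is approached.

The rigorous theory has been concerned with the location of the threshold. Dirr, Dondl and Scheutzow \cite{DDS} proved that small stresses are pinned. Courte, Dondl and Ortiz \cite{CDO} proved Taylor scaling: for obstacles of density $\rho$, the dislocation is pinned at over-stresses below $c\sqrt\rho$ and ballistic above $C\sqrt\rho$. Fischer and Ingmanns \cite{FI1,FI2} recently obtained a finite-size criterion for ballistic motion and, away from the threshold, quantitative homogenization. These results do not describe the transition itself. For related models, the pinning and ballistic thresholds are known to agree in some cases \cite{BT} and to differ in others \cite{DS}, and a square-root law for the velocity holds in nondegenerate periodic media \cite{DY}.

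Two descriptions of the critical state have been proposed. In the first, a line among weak obstacles remains {\sl self-affine}, so that it keeps its orientation on large scales, and only strong disorder produces percolation-like shapes (cf., e.~g., \cite{JR}). In the second, overhangs prevail on large scales for every strength of the disorder. The second was put forward by Drossel and Dahmen \cite{DD} for the random-field Ising model. It was conjectured by Grassberger \cite{Gr} for planar isotropic media in general, and observed by Kolton, Ferrero and Rosso \cite{KFR} in a continuum model.

In this article, we prove the qualitative content of the second description for the model of \cite{CDO}. We show that the curves which block the dislocation at the critical stress cross a rectangle with a probability that stays away from $0$ and $1$, uniformly in the size of the rectangle. Continuity of the transition, power-law bounds and fractality are deduced from this. We do not identify the critical exponents.

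For Bernoulli percolation, such {\sl box-crossing} estimates are due to Russo, Seymour and Welsh \cite{Ru,SW}; see \cite{KST} for a general theory. That theory uses the fact that two intersecting paths can be joined. Blocking curves are oriented, and at an intersection they can be joined only by a right turn. A left turn needs additional obstacles, which may displace the equilibrium of the dislocation arbitrarily far away. We insert these obstacles by a multi-valued map argument, an idea taken from percolation in slabs \cite{DST,NTW,BS}. The main difficulty is to show that the place of insertion can be recovered afterwards (Lemma \ref{lem:glue}). Rotation invariance then converts one left turn into closed blocking curves, i.~e., Orowan loops, of every size.

Section \ref{sec:model} states the results. Section \ref{sec:barriers} relates the evolution to blocking curves. The lower and upper crossing bounds are proved in Sections \ref{sec:lower} and \ref{sec:upper}, and their consequences in Section \ref{sec:critical}. Section \ref{sec:above} shows that the motion is ballistic at every larger stress.

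\subsection{The mathematical model and the main result}\label{sec:model}

\begin{definition}[Obstacles]
Let $\Pi$ be a Poisson point process in $\R^2$ of intensity $\rho$, and let $f>0$ and $r_1>r_0>0$. Set
\[
O=\bigcup_{x\in\Pi}B\bigl(x,\tfrac{r_0+r_1}2\bigr),\qquad \varphi=f\,\eta*\chi_O ,
\]
where $\eta$ is the standard radial mollifier supported in $B(0,\frac{r_1-r_0}2)$.
\end{definition}

We choose the unit of length so that $r_1\le\frac12$. The value $\varphi(x)\in[0,f]$ is an increasing function of $\Pi\cap B(x,r_1)$, and it equals $f$ within distance $r_0$ of $\Pi$. The function $\varphi$ is smooth and has a deterministic Lipschitz constant $L$.

A dislocation is oriented so that the slipped region lies on its right. Its curvature $\kappa$ is positive where it turns left. Let $\tau_0\ge0$ be the lattice friction, and write the applied stress as $\tau_0+F$ with $F>0$. The normal velocity $v_n$ satisfies
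\[
v_n+(\tau_0+\varphi)\,\partial|\cdot|(v_n)\ni\kappa+\tau_0+F .
\]
Solving for $v_n$ leads to the level-set equation
\begin{equation}\label{eq:ls}
u_t=|\nabla u|\,g\Bigl(x,\div\tfrac{\nabla u}{|\nabla u|}+\tau_0+F\Bigr),\qquad
g(x,s)=\operatorname{sign}(s)\bigl(|s|-\tau_0-\varphi(x)\bigr)_+ .
\end{equation}
In \cite{CDO} the obstacle term is cut off away from the zero level set. We omit the cut-off, so that \eqref{eq:ls} is geometric and the standard existence, comparison and stability theory of viscosity solutions applies \cite{GGIS,BSS,Giga}.

The initial datum is the signed distance to $\partial\Omega_0$, positive in $\Omega_0$ and truncated at $\pm1$. For the {\sl straight dislocation}, $\Omega_0=\{x_2<0\}$. For a {\sl loop}, $\Omega_0=B(0,r)$ with $r\ge1+1/F$. Both data are stationary subsolutions, so the slipped region $\Omega(t)=\{u(\cdot,t)>0\}$ increases with $t$. Put $\Omega_\infty=\bigcup_t\Omega(t)$. For the straight dislocation, define
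\[
h(t)=\sup\{x_2:x\in\Omega(t),\ |x_1|\le t\},\qquad
h_\infty=\sup\{x_2:x\in\Omega_\infty,\ |x_1|\le1\}.
\]
Let $\underline v(F)$ and $\overline v(F)$ be the lower and upper limits of $h(t)/t$. They are deterministic by ergodicity. We call the straight dislocation {\sl pinned} if $\Omega_\infty$ lies below the graph of a locally bounded function.

\begin{definition}[Barriers and islands]
An {\sl $F$-barrier} is a smooth, simple, oriented arc or closed curve along which $\kappa+F<\varphi$. An {\sl island} is a compact region whose boundary, oriented counterclockwise, is a closed barrier.
\end{definition}

A barrier is thus a piece of a strict stationary supersolution. By a {\sl cell} we mean a closed unit square of the lattice $\Z^2$. Constants $c,C,\alpha>0$ may depend on $f,r_0,r_1,\rho$ and may change from line to line.

\begin{theorem}[The critical state]\label{thm:main}
For all $f,r_0,r_1$ and all sufficiently small $\rho>0$ there is $F_c>0$ such that the straight dislocation is almost surely pinned if $F<F_c$, and $\underline v(F)>0$ if $F>F_c$. At $F=F_c$ the following statements hold.
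\begin{enumerate}
\item For every $\lambda>0$ there is $c_\lambda>0$ such that, for all large $n$,
\[
c_\lambda\le\PP\bigl(\text{a barrier crosses $[0,\lambda n]\times[0,n]$ from left to right}\bigr)\le1-c_\lambda .
\]
For large $n$ this probability is at most $Ce^{-c\lambda}$, uniformly in $\lambda$.
\item For the straight dislocation, almost surely all components of $\R^2\setminus\Omega_\infty$ are bounded, and $h(t)\le t^{1-\alpha}$ for all large $t$.
\item For a loop of sufficiently large radius $r$ and all $R\ge r$,
\[
c\,(r/R)^{C}\le\PP\bigl(\Omega_\infty\not\subset B(0,R)\bigr)\le C\,(r/R)^{\alpha}.
\]
\item For the straight dislocation and large $n$, the number $N_n$ of cells of the box $\mathsf B_n=[-n,n]\times[n,2n]$ that meet $\Omega_\infty$ satisfies
\[
c\,n^{1+\alpha}\le\E N_n\le C\,n^{2-\alpha}.
\]
With probability at least $1-Ce^{-c\sqrt n}$, every connected subset of $\overline{\Omega_\infty}\cap\mathsf B_n$ of diameter at least $n/2$ meets at least $cn^{1+\alpha}$ cells.
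\end{enumerate}
\end{theorem}

\begin{theorem}[Continuity of the transition]\label{thm:cont}
In the same setting, $\E h_\infty<\infty$ for $F<F_c$, and
\[
\lim_{F\uparrow F_c}\E h_\infty=\infty,\qquad \lim_{F\downarrow F_c}\overline v(F)=0 .
\]
If the force is kept at $F_c(\rho)$ and the density is lowered to $\rho'$, then $\overline v\le C(\rho-\rho')^\alpha$.
\end{theorem}

\begin{proof}
The assertions on $F<F_c$ and on $\underline v$ are Proposition \ref{prop:sub} and Theorem \ref{thm:ballistic}. Part (1) is proved in Section \ref{sec:upper}. Everything else is proved in Section \ref{sec:critical}.
\end{proof}

The force $F_c$ is the one for which \cite{CDO} establishes Taylor scaling. Part (1) excludes a self-affine critical state: the probability that a barrier spans a given rectangle of length $\ell$ and width $o(\ell)$ tends to zero. This holds however weak the obstacles are. Part (4) applies in particular to the arrested dislocation $\partial\Omega_\infty$.

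\section{Barriers and Comparison}\label{sec:barriers}

Unless stated otherwise, $0<F\le1$. A closed set $U$ is {\sl $F$-stable} in an open set $W$ if $\kappa(x)+F\le\varphi(x)$ for every smooth curve that passes through a point $x\in U\cap W$ and, near $x$, has $U$ on its closed left side. A {\sl chain} is a finite sequence of points with steps of length at most $1$. We write $U(t)=\R^2\setminus\Omega(t)$, also for $t=\infty$.

\begin{lemma}[Comparison]\label{lem:flow}\leavevmode
\begin{enumerate}
\item[(a)] An island disjoint from $\overline{\Omega_0}$ is disjoint from $\Omega_\infty$.
\item[(b)] Every point of $\Omega(t)$ is joined to $\Omega_0$ by a chain in $\Omega(t)$ with at most $6t+1$ steps.
\item[(c)] Suppose that a smoothly moving curve passes through $x\in U(t)$ at time $t>0$, and has $U(s)$ on its left near $x$ for all $s\le t$ close to $t$. Then its leftward normal velocity at $(x,t)$ is at least $\kappa+F-\varphi(x)$. Moreover, $U(\infty)$ is $F$-stable in $\R^2$.
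\end{enumerate}
\end{lemma}

\begin{proof}
(a) The curves parallel and close to the boundary of the island are barriers. An increasing function of the distance to the island, equal to $0$ on it and to $1$ outside a small neighborhood, is therefore a stationary supersolution above $u(\cdot,0)$.

(b) An unslipped disc of radius in $[\frac12,1]$ shrinks at speed at most $2+F\le3$. By comparison, $\overline B(x,1)\subset U(s)$ implies $x\in U(s+\frac16)$. Iterate this backward in time.

(c) The function $\chi_{\Omega(t)}$ is a supersolution of \eqref{eq:ls} by \cite{BSS}. So is $\chi_{\Omega_\infty}$, the lower half-relaxed limit of its time translates. Test with the signed distance to the curve and use $g(x,s)\ge s-\tau_0-\varphi(x)$.
\end{proof}

A barrier remains a barrier under small $C^2$ perturbations, under a small increase of $F$, and when obstacles are added. In particular, finitely many barriers can be made transversal by small translations. A clockwise circle of radius less than $1/F$ is a barrier in every configuration.

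\begin{lemma}[Surgery]\label{lem:surgery}\leavevmode
\begin{enumerate}
\item[(a)] Let a simple curve consist of finitely many barriers, joined at corners that turn right by angles in $(0,\pi)$. Rounding the corners on their right side makes it a barrier, with arbitrarily small changes of position and length.
\item[(b)] Let $J_1,\dots,J_m$ be open, piecewise smooth Jordan domains with connected union $J$. Suppose that each counterclockwise boundary $\partial J_i$ is a barrier near each of its points outside $J$. Then, given a compact subset of $J$ and an open convex set containing $\overline J$, there is an island between the two.
\item[(c)] Let $J_0,\dots,J_m$ be disjoint islands, except that $J_m=J_0$ is allowed. Let $\gamma_k$ be a barrier from the interior of $J_{k-1}$ to the interior of $J_k$ that meets no other $J_i$. Suppose that the $\gamma_k$ are disjoint outside the interiors of the islands. Then there is a barrier from $J_0$ to $J_m$, closed if $J_m=J_0$, that follows $\gamma_1,\partial J_1,\gamma_2,\dots$ arbitrarily closely.
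\end{enumerate}
\end{lemma}

\begin{proof}
(a) Near a corner the curve is, in suitable coordinates, the graph of the minimum of two smooth functions. Replace the minimum by a regularized minimum. Where one of the two weights is close to $1$, the strict inequality persists by continuity. Elsewhere the second derivative is very negative.

(b) Small translations preserve the hypotheses and put the boundaries in general position. The outer boundary of the union is then a Jordan curve as in (a).

(c) Make the curves transversal. Keep the part of $\gamma_k$ between its last exit from $J_{k-1}$ and its next entrance into $J_k$, and join these parts counterclockwise along the $\partial J_k$. All corners turn right, so (a) applies.
\end{proof}

\begin{lemma}[Barriers from stable sets]\label{lem:stable}
Let $U$ be closed and $F$-stable in $W$, and let $F'<F$. For almost every small $\eps>0$, the set $\partial_\eps U=\{\dist(\cdot,U)=\eps\}$ is a one-dimensional manifold without boundary. Every compact arc in it at distance greater than $\eps$ from $\R^2\setminus W$ is a uniform limit of $F'$-barriers.
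\end{lemma}

\begin{proof}
In the plane, almost every $\eps$ is a regular value of the distance function in the sense of Clarke \cite{Ferry,Fu}. For such $\eps$, the set $U^\eps=\{\dist(\cdot,U)\le\eps\}$ is locally the subgraph of a Lipschitz function. This function is semiconvex, because $U^\eps$ is a union of discs of radius $\eps$. Orient $\partial_\eps U$ with $U^\eps$ on its left. Its tangent angle $\theta$ then has locally bounded variation, and the singular part of $d\theta$ is nonpositive.

Let $x$ be a point of second differentiability and $y$ a nearest point of $U$. Since $U+x-y\subset U^\eps$, a curve touching $U^\eps$ at $x$ can be translated to touch $U$ at $y$. Stability gives
\[
d\theta\le(\varphi+L\eps-F)\,ds .
\]
Take $L\eps<F-F'$ and mollify $\theta$ in arclength. The resulting curves converge uniformly and eventually satisfy $\kappa+F'<\varphi$. They are injective on parameter intervals of a fixed length, on which $\theta$ varies by less than $\pi$. Hence they are eventually simple.
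\end{proof}

For $n\ge1$ define the increasing events
\begin{gather*}
\cA_F(x,n)=\{\text{an $F$-barrier of diameter greater than $n$ meets }B(x,n)\},\\
\cA^-_F(x,n)=\bigcap_{F'<F}\cA_{F'}(x,n),
\end{gather*}
and put $a_F(n)=\PP(\cA_F(0,n))$. Passing to a subarc shows that both events depend only on $\Pi\cap B(x,3n)$. For $m\le n$, the event $\cA_F(x,n)$ is covered by $C(n/m)^2$ events $\cA_F(y,m)$. We shall often use the following consequence of the Harris inequality \cite{LP}: if $\mathcal E$ is covered by $N$ increasing events of probability $q$, then
\begin{equation}\label{eq:sqrt}
\PP(\mathcal E)\le1-(1-q)^N\le Nq .
\end{equation}

\begin{corollary}\label{cor:sep}
Let $U$ be closed and $F$-stable in $B(x,3n)$. If each of $U$ and $\R^2\setminus U$ contains a continuum of diameter greater than $n$ that meets $B(x,n)$, then $\cA_F^-(x,n)$ occurs.
\end{corollary}

\begin{proof}
For small $\eps$ the set $\partial_\eps U$ separates the two continua. Since the plane is simply connected, so does one of its components. This component meets $B(x,n)$. It is unbounded or encloses one of the continua, so its diameter exceeds $n$. Apply Lemma \ref{lem:stable} to a subarc.
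\end{proof}

To work exactly at the critical force we must remove the loss from $F$ to $F'$.

\begin{lemma}[Gain of force]\label{lem:gain}
For $n\ge10$ there is $\eps(n)>0$, independent of $F$ and $\Pi$, such that on $\cA_F(x,n)$ the disc $B(x,4n)$ contains an $(F+\eps(n))$-barrier of diameter greater than $n/2$. Consequently, $\cA^-_F(x,n)$ is covered by a bounded number of events $\cA_F(y,n/2)$.
\end{lemma}

\begin{proof}
\textit{Step 1: A curve of bounded length.}
Take a subarc of diameter $n$ and two points on it at distance $n$. After a rigid motion, we obtain a barrier $\gamma\subset\{|x_2|<n\}$ that crosses a strip $\Sigma=(a,b)\times\R$ from left to right, where $0<a<\frac12$ and $n-\frac12<b<n$. Let $\tilde\varphi\le\varphi$ be $\varphi$ times a smooth cut-off, equal to $1$ for $x_2\ge-n$ and to $0$ for $x_2\le-n-1$. Minimize
\[
\operatorname{Per}(E;\Sigma)+\int_{E\cap\{x_2>-n-2\}}(\tilde\varphi-F)
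\]
among the sets $E\subset\Sigma$ that lie below $\gamma$ and contain $\Sigma\cap\{x_2<-n-2\}$. A minimizer contains $\Sigma\cap\{x_2<-n-1\}$, since otherwise adding this set lowers the energy. Comparison with this set shows that its perimeter is at most $Cn^2$.

The minimizer does not touch $\gamma$. Indeed, near any point push $\gamma$ slightly to its right by a small bump. Translates of the new curve foliate a neighborhood by barriers, so their left normal $\nu$ satisfies $\div\nu>F-\varphi$. By the divergence theorem, removing from $E$ its part beyond the new curve lowers the energy, unless that part is null.

Hence $E$ is an unconstrained local minimizer in $\Sigma$. Its boundary consists of disjoint smooth curves with $\kappa=\tilde\varphi-F$, see \cite{Maggi}. Let $\gamma^*$ be the lowest one that separates the two ends of $\Sigma$. It runs from left to right, has length at most $Cn^2$, and $\kappa$ and $\kappa'$ are bounded along it.

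\textit{Step 2: Perturbation.}
Let $s$ be arclength and $\nu$ the left normal of $\gamma^*$. Put $w(s)=\eps e^{Ms}$ and $\tilde\gamma=\gamma^*-w\nu$. As long as $w,w',w''$ are small, the curvature of $\tilde\gamma$ is $\kappa-w''+O(w+w')$. Choose first $M$ large and then $\eps=\eps(n)$ small. The curvature of $\tilde\gamma$ is then at most $\varphi(\tilde\gamma)-F-\eps$.

Let $U$ be the closure of the union of the region above $\gamma^*$ and the collar $\{\gamma^*(s)-t\nu(s):0\le t\le w(s)\}$. The collar map is a local diffeomorphism. So in $\{1<x_1<n-1\}$ each boundary point of $U$ lies on a piece of $\tilde\gamma$ whose left side belongs to $U$. Thus $U$ is $(F+\eps)$-stable there. For small $\delta$ the set $\partial_\delta U$ separates the two ends of $[2,n-2]\times\R$, so it contains an arc joining the two sides. Lemma \ref{lem:stable} gives the required $(F+\eps/2)$-barrier.
\end{proof}

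\section{Crossing Lower Bound}\label{sec:lower}

Fix an integer $R_0\ge\max\{6,2/f\}$ and set
\[
K=R_0+100,\qquad F_0=\frac1{20K}.
\]
If $F\le F_0$, every disc of radius at least $R_0$ contained in $\{\varphi=f\}$ is an island, and every clockwise circle of radius less than $20K$ is a barrier.

\subsection{The critical force}
For $m\ge2$ let $\cG_F(m)$ be the event that there is an island $J$ with $[-m,m]^2\subset J\subset[-2m,2m]^2$. Call a site of $m\Z^2$ {\sl good} if the corresponding translate of this event occurs. The range of dependence of these sites is bounded. By \cite{LSS} there is thus an absolute constant $p_*<1$ such that, if $\PP(\cG_F(m))>p_*$, the diameters of the clusters of bad sites (with diagonal adjacency) have exponential tails. Define
\[
F_c=\sup\{F:\ \PP(\cG_F(m))>p_*\text{ for some }m\ge2\}.
\]
Since $\cG_F(m)=\bigcup_{F'>F}\cG_{F'}(m)$, we have
\begin{equation}\label{eq:notgood}
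\PP(\cG_{F_c}(m))\le p_*\quad\text{for all }m\ge2 .
\end{equation}

\begin{proposition}\label{prop:sub}
For small $\rho$ we have $0<F_c\le F_0$. If $F<F_c$, the straight dislocation is almost surely pinned and $\E h_\infty<\infty$. Moreover, $a_{F_c}(n)\ge c$ for all $n\ge5$.
\end{proposition}

\begin{proof}
Let $m$ be large. With probability greater than $p_*$ there is, within distance $m/10$ of each corner of $[-\frac32m,\frac32m]^2$, a disc of radius $R_0$ on which $\varphi=f$. Join their centers in counterclockwise order by arcs of curvature $-1/(100m)$. For small $F$, Lemma \ref{lem:surgery}(c) gives $\cG_F(m)$. Hence $F_c>0$.

Let $F<F_c$, and take $m$ as in the definition of $F_c$. By Lemma \ref{lem:flow}(a), the site nearest to a point of $\Omega_\infty$ of height greater than $3m$ is bad. By Lemma \ref{lem:flow}(b), the cluster of this site reaches down to height $4m$. So $h_\infty$ has exponential tails, and pinning follows by stationarity. Also, with probability tending to $1$, the disc $B(0,0.9n)$ contains a path of good sites of diameter greater than $n$. Lemma \ref{lem:surgery}(b) then shows that
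\begin{equation}\label{eq:toone}
a_F(n)\to1\quad\text{for }F<F_c .
\end{equation}

Next we observe that
\begin{equation}\label{eq:void}
\text{a simple arc with $\kappa<-F$ has diameter at most $\pi/F$.}
\end{equation}
Indeed, the subarc between two points realizing the diameter is a crosscut of a strip. By the theorem of turning tangents its total curvature is at least $-\pi$. It follows that every long barrier lies in $\bigcup_{x\in\Pi}B(x,4/F)$. For $F=C_0\sqrt\rho$ with $C_0$ a large absolute constant, the clusters of this Boolean model have exponential tails, and $a_F(n)\to0$. By \eqref{eq:toone}, $F_c\le C_0\sqrt\rho$. This is at most $F_0$ for small $\rho$.

Finally, $\cA_F(0,100n)$ implies two independent events from a family of boundedly many events $\cA_F(y,n)$. Thus $a_F(100n)\le C_1a_F(n)^2$ with $C_1$ absolute. With \eqref{eq:toone} this gives $a_F(n)\ge1/C_1$ for all $F<F_c$ and $n\ge1$. Hence $\PP(\cA^-_{F_c}(0,n))\ge1/C_1$, and Lemma \ref{lem:gain} completes the proof.
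\end{proof}

The inequality $F_c\le F_0$ is the only use we make of the smallness of $\rho$.

\subsection{Gluing by a left turn}
In this subsection $0<F\le F_0$. Let $\Sigma=[0,n]\times\R$, and call its two boundary lines {\sl walls}. Let $Q\subset(-2n,2n)^2$ be open and convex. A {\sl crossing} is a barrier in $Q\cap\Sigma$ from the left wall to the right wall which meets the walls only at its ends, and transversally. Let $S(\gamma)$ be the closed part of $\Sigma$ below a crossing $\gamma$, and let $\Lambda(\gamma)$ be the family of cells meeting $S(\gamma)$. We identify a family of cells with its union when speaking of distances.

Given two crossings, there is a crossing strictly below both. To see this, push both slightly to their right, make them transversal, and round the corners of their lower envelope. Since $\Lambda(\gamma)$ takes finitely many values, it has a least value $\Lambda=\Lambda(\Pi)$ whenever a crossing exists. The event $\{\Lambda=\lambda\}$ depends only on the points of $\Pi$ within distance $r_1$ of $\lambda$.

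A crossing $\gamma$ is {\sl taut} if no crossing $\gamma'$ with $S(\gamma')\subset S(\gamma)$ is shorter by more than $\frac12$. There is a taut crossing weakly below any given crossing.

\begin{lemma}[No thin necks]\label{lem:neck}
Let $\gamma$ be a taut crossing.
\begin{enumerate}
\item[(a)] Let $D=B(z,r)$, with $1\le r<20K$, have its closure in the interior of $\Sigma$ and its boundary transversal to $\gamma$. If two points of $\gamma$ are joined by an arc in $D$ that otherwise lies in the interior of $S(\gamma)$, then the part of $\gamma$ between them lies in $B(z,5r)$.
\item[(b)] If $\overline B(z,10K)$ lies in the interior of $\Sigma$, then at most $31$ components of $\gamma\cap B(z,10K)$ meet $\overline B(z,K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V$ be the component of $D\cap\operatorname{int}S(\gamma)$ containing the interior of the joining arc. Its boundary consists alternately of pieces of $\gamma$ and of arcs of $\partial D$. One of these arcs separates $V$ from the lower end of $\Sigma$. Each of the others cuts off a bounded pocket of $S(\gamma)$, enclosed by that arc and by a subarc of $\gamma$.

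The arcs of the second kind lie in $Q$. Indeed, from a point of $\partial D\setminus Q$ there is, by convexity, a ray that avoids both $D$ and $Q$, and such a ray could not leave a pocket.

Replace the subarc of $\gamma$ around each pocket by the corresponding arc of $\partial D$. These arcs are traversed clockwise, and all corners turn right. After rounding we obtain a crossing below $\gamma$. By tautness, the replaced subarcs have total length at most $2\pi r+1$. So they lie within distance $\pi r+\frac12$ of $\overline D$. The part of $\gamma$ between the two given points consists of such subarcs and of pieces of $\partial V$.

(b) Take a circle about $z$, of radius in $(4K,5K)$, transversal to $\gamma$. Its arcs in $S(\gamma)$ pair off its intersections with $\gamma$. Let $X=\{K<|x-z|<10K\}$. Apply (a) with $r$ close to $0.55K$. It shows that an arc of length at most $K$ pairs two points of the same component of $\gamma\cap X$. A component joining the two boundary circles of $X$ meets our circle an odd number of times, so it contains an end of an arc longer than $K$. There are at most $31$ such arcs, and hence at most $62$ such components. Each component counted in (b) contains two of them.
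\end{proof}

Fix a point $b$ on the left wall, let $T$ be the ray going up from $b$, and let $\sigma\in[1000K,n]$. Assume that all points of $\Sigma$ in or vertically below $Q$ have distance at least $\sigma$ from $T$. Put
\[
H=\{x\in[0,n]\times[-3n,3n]:\ \dist(x,\partial\Sigma\setminus T)\ge\sigma\}.
\]
A {\sl return} is a barrier in $H$ that ends on the left wall. A {\sl cup} is a barrier in $[0,n]\times[-4n,4n]$ that avoids $B(b,\sigma/2)$, starts on the left wall below $b$, and ends on it above $b$.

\begin{lemma}[Gluing]\label{lem:glue}
There is $c>0$, depending only on $f,r_0,r_1,\rho$, such that
\[
\PP(\text{there is a cup})\ge c\sum_\lambda\PP(\Lambda=\lambda)\,\PP(\text{some return meets }\lambda).
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the event that a cup exists. Let $\mathcal E$ be the event that there is a crossing, and a return that avoids $\Lambda$ and starts at distance $2$ from it. A return meeting $\lambda$ has a final piece that starts at distance $2$ from $\lambda$ and comes no closer. The existence of such a piece is independent of $\{\Lambda=\lambda\}$. So the sum in the statement is at most $\PP(\mathcal E)$, and it suffices to prove
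\[
\PP(\mathcal E\setminus\mathcal C)\le C\,\PP(\mathcal C).
\]
All discs used below are centered within $25K$ of both $Q\cap\Sigma$ and $H$. They therefore stay away from the walls.

\textit{Step 1: Choice of a junction.}
Let $\Pi\in\mathcal E\setminus\mathcal C$. Choose a taut crossing $\Gamma$ with $\Lambda(\Gamma)=\Lambda$. Choose a return $\omega:[0,\ell]\to H$ as in $\mathcal E$, parametrized by arclength and stopped when it first meets the wall.

A {\sl bridge to $s$} is a clockwise circular arc of radius at most $11K$ from a point of $\Gamma$ to $\omega(s)$, which is otherwise disjoint from $S(\Gamma)\cup\omega[s,\ell]$ and reaches $\omega$ transversally from its right. If bridges exist, choose one whose parameter $s^*$ is within $1$ of the supremum. Let $p$ be its starting point, and let $\omega^*$ be this bridge followed by $\omega[s^*,\ell]$. The corner of $\omega^*$ turns right. If there is no bridge, put $s^*=0$ and $\omega^*=\omega$, and let $p$ be a point of $\Gamma$ nearest to $\omega(0)$.

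Let $z\in\Z^2$ be nearest to $p$. In both cases $\omega^*$ starts in $B(z,R_0)$, and
\begin{equation}\label{eq:nobridge}
\text{there is no bridge to any $s\ge s^*$ with }\omega(s)\notin B(z,23K).
\end{equation}
Call the components in Lemma \ref{lem:neck}(b) {\sl visits}. There are at most $31$ of them. We can therefore choose an integer $R\in[R_0,R_0+62]$ such that no visit has its distance from $z$ in $(R,R+2]$. With $B=\overline B(z,R+2)$, this means that
\begin{equation}\label{eq:clean}
\text{every visit that meets $B$ also meets $\overline B(z,R)$.}
\end{equation}
Let $\mathcal E_{z,R}$ be the part of $\mathcal E\setminus\mathcal C$ on which the pair $(z,R)$ is chosen. The choices can be made measurably, by taking $\Gamma$ and a slight extension of $\omega$ from a countable dense family of curves.

\textit{Step 2: Insertion of obstacles.}
Divide the cells into equal small squares of area $\mu$ and diameter at most $r_0$. Let $\mathcal Q$ be the family of those meeting $\overline B(z,R+1)$. Let $\mathcal E^*_{z,R}$ consist of the configurations $\Pi'$ in which every square of $\mathcal Q$ is occupied, and from which some $\Pi\in\mathcal E_{z,R}$ is obtained by emptying some of these squares. Decomposing $\mathcal E_{z,R}$ according to the set of empty squares gives
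\begin{equation}\label{eq:energy}
\PP(\mathcal E_{z,R})\le\sum_{\mathcal Q'\subset\mathcal Q}(e^{\rho\mu}-1)^{-|\mathcal Q'|}\,\PP(\mathcal E^*_{z,R})\le C\,\PP(\mathcal E^*_{z,R}).
\end{equation}
The field of $\Pi'$ is at least that of $\Pi$, agrees with it outside $B$, and equals $f$ on $\overline B(z,R+1)$.

Take a closed disc $D$ about $z$, of radius in $(R,R+1)$, transversal to $\Gamma$ and $\omega^*$. Let $e$ be the last point of $\omega^*$ in $D$, and let $\beta$ be the part of $\omega^*$ from $e$ onward. Follow $\Gamma$ until it meets $D$, then follow $\partial D$ counterclockwise to $e$, and then follow $\beta$. After rounding, this is a cup for $\Pi'$. Hence $\mathcal E^*_{z,R}\subset\mathcal C$.

Let $\gamma$ be the part of $\Gamma$ before its first visit that meets $B$. The cup lies in $\gamma\cup\beta\cup B(z,24K)$. Define
\[
Y=D\cup\bigl(S(\Gamma)\cap B\bigr)\cup\{\text{visits that meet }B\}\subset B(z,10K).
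\]
This set is path connected: from a point of $S(\Gamma)\cap B$, move toward $z$ until $D$ or $\Gamma$ is met, and use \eqref{eq:clean}. It is disjoint from $\gamma$ and meets $\beta$ only at $e$.

\textit{Step 3: Recovery of the junction.}
We claim that
\begin{equation}\label{eq:recover}
\Pi'\in\mathcal E^*_{z_1,R_1}\cap\mathcal E^*_{z_2,R_2}\quad\Longrightarrow\quad|z_1-z_2|\le100K .
\end{equation}
Each configuration then lies in boundedly many of the sets $\mathcal E^*_{z,R}$, and summing \eqref{eq:energy} proves the lemma.

Suppose that $|z_1-z_2|>100K$. Give the index $i=1,2$ to the objects of Steps 1 and 2 for the two original configurations $\Pi_i$. Both $\Gamma_1$ and $\Gamma_2$ are crossings for $\Pi'$. Let $\Gamma_0$ be a taut crossing for $\Pi'$ strictly below both.

The curve $\Gamma_0$ meets $B_i$. Otherwise it would be a crossing for $\Pi_i$. By minimality of $\Lambda(\Gamma_i)$, a cell containing $p_i$ would then meet $S(\Gamma_0)$. Since $p_i\notin S(\Gamma_0)$, this cell would meet $\Gamma_0$. But the cell lies in $B_i$.

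As $\Gamma_0\subset S(\Gamma_i)$, it follows that $\Gamma_0$ meets $Y_i$. So there is a simple arc in $Y_i$ from a point $w_i\in\Gamma_0$ to $e_i$ that otherwise lies above $\Gamma_0$. By symmetry, assume that $w_1$ precedes $w_2$ on $\Gamma_0$. Write $\Gamma_0^-$ and $\Gamma_0^+$ for the parts of $\Gamma_0$ before and after $w_1$.

The arc from $w_1$ to $e_1$, followed by $\beta_1$, is a simple arc from $\Gamma_0$ to the left wall. It divides the region above $\Gamma_0$ into two parts. The bounded part $V$ is adjacent to $\Gamma_0^-$. The unbounded part $W$ is adjacent to $\Gamma_0^+$ and lies on the right of $\beta_1$. The curve $\gamma_1$ starts on the wall between $\Gamma_0$ and $\beta_1$, and meets neither $\Gamma_0$ nor the dividing arc. Hence $\gamma_1\cup\beta_1\subset\overline V$.

The first cup is a barrier for $\Pi'$, whereas $\Pi_2$ has no cup. So the first cup meets $B_2$, and therefore $\overline V$ meets $B_2$. Draw a segment from $w_2$ to a point of $\overline V\cap B_2$. It lies in $B(z_2,10K)$. Let $y$ be its first point in $\overline V$, and let $x$ be its last point on $\Gamma_0^+$ before $y$. The open segment $(x,y)$ lies either in the interior of $S(\Gamma_0)$ or in $W$. Let $D'$ be an open disc about $z_2$, of radius in $(10K,11K)$, transversal to $\Gamma_0$ and $\beta_1$.

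In the first case $y\in\Gamma_0^-$. Lemma \ref{lem:neck}(a) for $\Gamma_0$ and $D'$ gives $w_1\in B(z_2,55K)$. This contradicts $w_1\in B(z_1,10K)$.

In the second case $y\in\beta_1$. Consider the component of $W\cap D'$ containing $(x,y)$. Its boundary consists of arcs of $\partial D'$ alternating with pieces of $\Gamma_0^+$ or of $\beta_1$, and pieces of both kinds occur. Going around it clockwise, we find a clockwise arc of $\partial D'$ that runs in $W$ from $\Gamma_0^+$ to $\beta_1$. Its part after its last point in $S(\Gamma_1)$ is a bridge for $\Pi_1$. This bridge ends on $\beta_1$ outside $B(z_1,23K)$, which contradicts \eqref{eq:nobridge}. This proves \eqref{eq:recover}.
\end{proof}

\subsection{Islands of all sizes}
For $|x-y|=s$ let $Z(x,y)=\overline B(x,s)\cap\overline B(y,s)$ be the lens spanned by $x$ and $y$. Let $\cL_\delta(x,y)$ be the event that a barrier runs from $B(x,\delta s)$ to $B(y,\delta s)$ in the $\delta s$-neighborhood of $Z(x,y)$. A barrier of diameter greater than $s$ has a subarc of diameter $s$ whose ends are at distance $s$. This subarc lies in the lens of its ends. By compactness, $\cA_F(0,s)$ is covered by $N(\delta)$ rotated translates of $\cL_\delta(x,y)$. Thus \eqref{eq:sqrt} gives
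\begin{equation}\label{eq:lens}
\PP(\cL_\delta(x,y))\ge1-(1-a_F(s))^{1/N(\delta)} .
\end{equation}

The next lemma makes a barrier start on a prescribed curve. It rests on a quantitative form of the known fact that the sum of two non-parallel planar continua is large (cf.\ \cite{BJJ}).

\begin{lemma}[Hitting]\label{lem:hit}
Let $0<\eps<1$, $Z\subset\overline B(x,3n)$ and $|x-y|\ge4\eps n$. Suppose that with probability $q$ a barrier runs in $Z$ from $B(x,\eps n)$ to $B(y,\eps n)$. Let $\Gamma$ be a deterministic arc through $x$ of diameter at least $2\eps n$. Then with probability at least $c\eps q$ a barrier runs from $\Gamma$ to $B(y,10\eps n)$ in the $10\eps n$-neighborhood of $Z$.
\end{lemma}

\begin{proof}
If two arcs $X,X'$ have chords $v,v'$, then $X-X'$ has area at least $|\det(v,v')|$. Indeed, if $v,v'$ are independent, the arcs project to loops of intersection number $\pm1$ in the torus $\R^2/(v\Z+v'\Z)$. All translates of these loops intersect, so $X-X'$ projects onto the torus.

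Let $X$ be a piece of $\Gamma$ from $x$ to its first point at distance $\eps n$. Let $X'$ be the initial piece of the barrier up to distance $\eps n$ from its start. For one of the two rotations about $x$ by the angles $0$ and $\eps$, the chords satisfy $|\det(v,v')|\ge\eps^2n^2\sin(\eps/2)$. So the translations that make the rotated piece meet $X$ have at least this area, and they have length at most $3\eps n$. These motions displace $Z$ by at most $6\eps n$. Integrate over the motions and use the invariance of $\Pi$.
\end{proof}

Let $\cI_F(x,n)$ be the event that there is an island $J$ with $B(x,3n)\subset J\subset B(x,An)$. Here $A\ge4$ is an absolute constant, fixed in the next proof. This event depends only on the points of $\Pi$ in $B(x,2An)\setminus B(x,2n)$.

\begin{theorem}[Lower bound]\label{thm:island}
There are $p>0$ and $n_0$ such that $\PP(\cI_{F_c}(0,n))\ge p$ for all $n\ge n_0$.
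\end{theorem}

\begin{proof}
We take $F=F_c$ and, in this proof only, measure lengths in units of $n$. By Proposition \ref{prop:sub} and \eqref{eq:lens}, lens events with a fixed tolerance have probability bounded below.

Let $\vartheta>0$ be a small absolute constant. Put $\delta=\vartheta^2/100$ and $b=(0,\vartheta/4)$, and let $Q$ be the open $\delta$-neighborhood of $Z(0,e_1)$. Then $\overline Q$ meets the walls only within distance $\vartheta/5$ of $0$ and $e_1$. The event $\cL_{\delta/10}(-\frac\delta5e_1,(1+\frac\delta5)e_1)$ provides a crossing. Hence $\sum_\lambda\PP(\Lambda=\lambda)\ge c$.

For each possible value $\lambda$, fix a curve $\Gamma_\lambda$ that is a crossing for some configuration and has $\Lambda(\Gamma_\lambda)=\lambda$. Call $\lambda$ {\sl high} if it contains a point of height greater than $\vartheta$, and {\sl low} otherwise. We take for $\sigma$ a sufficiently small constant depending on $\vartheta$.

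\textit{Step 1: High values.}
If $\lambda$ is high and $n$ is large, $\Gamma_\lambda$ contains a point $x$ with $x_2\ge\vartheta/2$. The points of $\overline Q\cap\Sigma$ with this property form a compact subset of the open strip. Put $y=(0,x_2)$. The lens $Z(x,y)$ meets the walls only at $y$, so its distance from $\partial\Sigma\setminus T$ is at least $c(\vartheta)$. Move $y$ to the left by $11\eps$, with $\eps=\eps(\vartheta)$ small, and apply Lemma \ref{lem:hit}. The resulting barrier reaches the left wall and stays in $H$ until then. So a return meets $\lambda$ with probability at least $c$.

\textit{Step 2: Low values.}
Suppose that the low values carry at least half of the total probability. Then, with probability at least $c$, a barrier runs from $B(0,\vartheta)$ to $B(e_1,\vartheta)$ within distance $2\vartheta$ of the half lens $Z^-=Z(0,e_1)\cap\{x_2\le0\}$.

For any $\lambda$, take $x\in\Gamma_\lambda$ with $x_1=0.1$. Then $|x_2|\le0.45$. Put $y=(0,x_2+\sqrt{0.99})$, so that $|x-y|=1$ and $y_2>0.5$. The orientation-preserving isometry taking $0,e_1$ to $x,y$ maps $Z^-$ into $[0,0.97]\times\R$, and the image meets the left wall only at $y$. Its distance from the right wall and from $\{0\}\times(-\infty,\frac14]$ is thus bounded below by an absolute constant. Rotate it counterclockwise about $x$ by the further angle $50\vartheta$, and apply Lemma \ref{lem:hit} with $\eps=\vartheta$. If $\vartheta$ is small, a return again meets $\lambda$ with probability at least $c$.

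In either case, Lemma \ref{lem:glue} shows that a cup exists with probability at least $c$.

\textit{Step 3: From cups to an island.}
Let $D$ be a large open disc that contains $\{0\}\times[-4,4]$ and has its closure in $\{x_1<\sigma/4\}$. A cup avoids the part of the cap $\overline D\cap\{x_1\ge0\}$ where $|x_2-b_2|<\sigma/4$. It starts in the cap below this part and ends in the cap above it. So, after a small perturbation, it has a subarc outside $\overline D$ that passes counterclockwise over the fixed arc
\[
I=\partial D\cap\{x_1>0,\ |x_2-b_2|<\sigma/5\}.
\]
This gives a Jordan domain containing $D\cup I$ whose boundary is a barrier outside $\overline D$.

A bounded number of rotations of $I$ about the center of $D$ cover $\partial D$. By the Harris inequality, all the correspondingly rotated cups exist with probability at least $p>0$. Lemma \ref{lem:surgery}(b) then gives an island that contains $D$ and lies within distance $2$ of it.
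\end{proof}

The events $\cI_{F_c}(x,n)$ are independent along a geometric sequence of scales. Hence, at $F_c$ and for $1\le r\le R$,
\begin{equation}\label{eq:cover}
\PP\bigl(\text{there is no island $J$ with }B(x,r)\subset J\subset B(x,R)\bigr)\le C(r/R)^\alpha .
\end{equation}

\section{Crossing Upper Bound}\label{sec:upper}

\begin{theorem}[Upper bound]\label{thm:upper}
For all large $n$ we have $a_{F_c}(n)\le\PP(\cA^-_{F_c}(0,n))\le1-c$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:gain} and \eqref{eq:sqrt}, it suffices to bound $a_{F_c}$. Suppose that $a_{F_c}(n)\to1$ along a sequence $n\to\infty$, and let $\eps>0$. By \eqref{eq:cover}, choose an integer $N\ge100$ such that an island lies between $B(x,5n)$ and $B(x,Nn/10)$ with probability at least $1-\eps$. Then choose $\delta$ such that, for large $n$, an island lies between $B(x,3\sqrt\delta\,n)$ and $B(x,n/10)$ with probability at least $1-\eps/N$. By \eqref{eq:lens}, we can take $n$ in the sequence so large that lens events of length $n$ and tolerance $\delta$ have probability at least $1-\eps/N$.

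Consider the square of side $Nn$ centered at the origin, oriented counterclockwise. On one side mark the points $y_0,\dots,y_N$ at spacing $n$. With probability at least $1-3\eps$, all events $\cL_\delta(y_{j-1},y_j)$ occur and every $y_j$ is covered by an island of the second kind. Consecutive enlarged lenses intersect only within distance $2\sqrt\delta\,n$ of their common marked point, and the other pairs are disjoint. Lemma \ref{lem:surgery}(c) gives a barrier from $B(y_0,n)$ to $B(y_N,n)$ within distance $n$ of the side.

Do this on all four sides, and cover the corners by islands of the first kind. The four barriers can meet only inside these islands. Lemma \ref{lem:surgery}(c) now gives a closed counterclockwise barrier that follows the boundary of the square within distance $Nn/9$. Thus $\PP(\cG_{F_c}(Nn/3))\ge1-16\eps$. For small $\eps$ this contradicts \eqref{eq:notgood}.
\end{proof}

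\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Put $m=n/(10A)$. Place points at spacing $m$ on the horizontal midline of the rectangle, continuing beyond both ends. By Theorem \ref{thm:island} and the Harris inequality, $\cI_{F_c}(x,m)$ occurs at all these points with probability at least $c_\lambda$. The boundary of the island given by Lemma \ref{lem:surgery}(b) then contains a left-to-right crossing.

Conversely, the crossing event is covered by a number, depending only on $\lambda$, of events $\cA_{F_c}(y,\lambda n/2)$. So the bound $1-c_\lambda$ follows from Theorem \ref{thm:upper} and \eqref{eq:sqrt}. For $\lambda>1$, a crossing implies $\cA_{F_c}(x,n)$ at every point $x$ of the midline. At spacing $6n$ these events are independent, which gives the exponential bound.
\end{proof}

\section{Geometry and Speed at the Yield Point}\label{sec:critical}

A chain is {\sl $\ell$-free} if it avoids the interior of every island of diameter at most $\ell$. By Lemma \ref{lem:flow}(a), a chain in $\overline{\Omega_\infty}$ at distance greater than $\ell$ from $\Omega_0$ is $\ell$-free. Islands of all sizes force such chains to make detours on all scales. This mechanism is due to Aizenman and Burchard \cite{AB}. We prove the version that we need.

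\begin{lemma}[Tortuosity]\label{lem:tort}
Given $p$ and $n_0$, there are $\alpha,c,C>0$ with the following property, at any force and density. Suppose that $\PP(\cI_F(0,n))\ge p$ for all integers $n\in[n_0,\ell]$, and let $N\ge\ell\ge1$. Then, with probability at least $1-Ce^{-cN/\ell}$, every $\ell$-free chain that starts in $B(0,10N)$ and has its ends at distance at least $N$ has at least $cN\ell^\alpha$ steps.
\end{lemma}

\begin{proof}
Let $M$ be a large integer with $M^2\ge n_0$. Put $m_k=M^{4k+2}$ and $\theta=1+\frac12M^{-2}$. Let $\cT_k(x)$ be the event that some $m_k$-free chain starts in $B(x,m_k)$ and reaches distance $m_k$ from its start in fewer than $\theta^km_k$ steps. This event depends only on $\Pi\cap B(x,4m_k)$. Write $q_k$ for its probability, so that $q_0=0$. We claim that, as long as $m_k\le\ell$,
\begin{equation}\label{eq:rec}
q_{k+1}\le CM^{16}\bigl(q_k^2+(1-p)^{M/(6A)}\bigr).
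\end{equation}

Write $n=m_k$ and consider the sites of $n\Z^2\cap B(0,3m_{k+1})$. Outside an event whose probability is bounded by the right side of \eqref{eq:rec}, the following hold.
\begin{enumerate}
\item[(i)] Any two sites at which $\cT_k$ occurs are less than $8n$ apart.
\item[(ii)] Every segment of length at least $(M-3)n$ between two sites passes within distance $n/\sqrt2$ of a site $x$ at which $\cI_F(x,n)$ occurs.
\end{enumerate}
For (ii) we used $M/(6A)$ sites along the segment at mutual distance at least $4An$.

Take an $m_{k+1}$-free chain from $B(0,m_{k+1})$, stopped on reaching distance $m_{k+1}$ from its start. Divide it into {\sl legs}, each of which ends at the first point at distance at least $n$ from its own start, and discard the incomplete last leg.

Any $M$ consecutive legs have displacement at most $Mn-n/M$. To see this, note that the polygon through their ends has length at most $M(n+1)\le Mn+n/M$. If its chord were longer than $Mn-n/M$, the polygon would stay within distance $n$ of the line of the chord. Every point of the chord would then be within $1.2n$ of the chain. Rounding the ends of the chord to sites and using (ii), we would find a point of the chain in $B(x,3n)$ with $\cI_F(x,n)$ occurring. This is impossible for an $m_{k+1}$-free chain.

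Call a leg {\sl short} if it has fewer than $\theta^kn$ steps. By (i), all short legs start in one disc of radius $9n$. Delete all legs from the first short leg to the last. At most two sequences of legs remain, with total displacement at least $(M^4-21)n$. By the preceding paragraph, they contain at least
\[
\frac{M^4-22}{1-M^{-2}}\ge\theta M^4
\]
legs. So the chain has at least $\theta^{k+1}m_{k+1}$ steps. This proves \eqref{eq:rec}. For large $M$ it follows by induction that $q_k\le M^{-17}$.

Now take $k$ maximal with $m_k\le\ell$. (If there is none, the lemma is trivial.) Divide a chain as in the statement into legs of size $m_k$, round their starting points to $m_k\Z^2$, and erase loops. This gives a self-avoiding path with bounded lattice steps and at least $N/(3m_k)-2$ sites, and distinct sites belong to distinct legs. The events $\cT_k$ have a bounded range of dependence and probability at most $M^{-17}$. Counting paths shows that, with probability at least $1-Ce^{-cN/m_k}$, they occur at no more than half of the sites of any such path. The chain then has at least $c\theta^kN$ steps, and $\theta^k\ge c\ell^\alpha$.
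\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
If $U(\infty)$ has an unbounded component, then Lemma \ref{lem:flow}(c) and Corollary \ref{cor:sep} show that $\cA^-_{F_c}(0,n)$ occurs for all large $n$. By Theorem \ref{thm:upper}, an unbounded component therefore exists with probability less than $1$. By ergodicity under horizontal translations, this probability is $0$.

Let $\alpha$ be the exponent of Lemma \ref{lem:tort}, and choose $\alpha'>0$ with $(1-\alpha')(1+\alpha/2)>1$. For a large integer $t$ put $N=t^{1-\alpha'}$ and $\ell=\sqrt N$. If $h(t)>3N$, Lemma \ref{lem:flow}(b) gives an $\ell$-free chain that starts in $B(0,8t)$, has displacement at least $N$, and has at most $6t+1$ steps. By Theorem \ref{thm:island} and Lemma \ref{lem:tort}, this has probability at most $Ct^2e^{-c\sqrt N}$. The Borel--Cantelli lemma and the monotonicity of $h$ give the claim.
\end{proof}

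\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $s\ge2r$ and $n=s/(10A)$. With probability at least $c$, the event $\cI_{F_c}(x,n)$ occurs at boundedly many points $x$ placed at spacing at most $n$ around $\partial B(0,s)$. By Lemma \ref{lem:flow}(a) and (b), we then have $\Omega_\infty\subset B(0,s)$. These events are independent for $s=2r,4r,8r,\dots$, which gives the upper bound.

Suppose next that $\Omega_\infty\subset B(0,R)$, and let $F'<F_c$. By Lemma \ref{lem:stable} there is a closed curve in $B(0,R)$ that surrounds $B(0,r/2)$ and whose arcs are limits of $F'$-barriers. Let $m$ be the largest power of $2$ not exceeding its maximal distance from the origin. The curve lies in $B(0,2m)$, has diameter greater than $m$, and $r/4\le m\le R$. Letting $F'\uparrow F_c$, we see that $\{\Omega_\infty\subset B(0,R)\}$ is covered by at most $C\log(2R/r)$ events $\cA^-_{F_c}(y,m)$. By Theorem \ref{thm:upper} and the Harris inequality, all of them fail with probability at least $c(r/R)^C$.
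\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
By \eqref{eq:cover} and Lemma \ref{lem:flow}(a), a cell of $\mathsf B_n$ meets $\Omega_\infty$ with probability at most $Cn^{-\alpha}$. This gives the upper bound on $\E N_n$.

Any two points of a connected set are joined by a chain in that set. A chain contained in $k$ cells has a subsequence that is a chain with the same ends and at most $Ck$ steps. So the assertion on connected sets follows from Lemma \ref{lem:tort} with $N=n/4$ and $\ell=\sqrt n$.

If the segment $[-2s,2s]\times\{s\}$ lies in $U(\infty)$, then $\cA^-_{F_c}(0,2s)$ occurs by Corollary \ref{cor:sep}. Hence, for large $s$,
\begin{equation}\label{eq:reach}
\PP\bigl(\Omega_\infty\text{ meets }[-2s,2s]\times\{s\}\bigr)\ge c .
\end{equation}
By stationarity, $\Omega_\infty$ meets $[-\frac n2,\frac n2]\times\{\frac32n\}$ with probability at least $c/6$. From such a point, Lemma \ref{lem:flow}(b) gives a chain in $\Omega_\infty\cap\mathsf B_n$ with displacement at least $n/4$. The same application of Lemma \ref{lem:tort} gives the lower bound on $\E N_n$.
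\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
At $F_c$, stationarity and \eqref{eq:reach} give $\PP(h_\infty\ge s)\ge c/s$ for large $s$, so $\E h_\infty=\infty$. Solutions of \eqref{eq:ls} depend monotonically and continuously on $F$. Hence the set $\Omega_\infty$ at $F_c$ is the increasing union of the sets $\Omega_\infty$ for $F<F_c$. Monotone convergence gives the first limit.

Fix a large $\ell$. Since $\cI_{F_c}=\bigcup_{F>F_c}\cI_F$, Theorem \ref{thm:island} gives $\PP(\cI_F(0,n))\ge p/2$ for all integers $n\in[n_0,\ell]$ once $F$ is close to $F_c$. Argue as in the proof of part (2), now with $\ell$ fixed and $N=Ct\ell^{-\alpha}$. We obtain $\overline v(F)\le C\ell^{-\alpha}$, with $C$ and $\alpha$ independent of $\ell$. This gives the second limit.

Lowering the density to $\rho'$ changes $\PP(\cI_{F_c}(0,n))$ by at most $C(\rho-\rho')n^2$. So the same argument applies with $\ell=c(\rho-\rho')^{-1/2}$.
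\end{proof}

\section{Ballistic Motion above the Yield Point}\label{sec:above}

It remains to show that the motion is ballistic for every $F>F_c$. We first trade force for density, by the method of Aizenman and Grimmett \cite{AG}. We then use a decision-tree argument in the manner of Duminil-Copin, Raoufi and Tassion \cite{DRT}. The Mecke formula, the Margulis--Russo formula and the Poincar\'e inequality for Poisson processes can be found in \cite{LP}. In this section constants may depend on the forces, and we write $a_{F,\rho}$ to display the density.

\begin{lemma}\label{lem:trade}
For $0<F'<F\le1$ there is $\delta>0$ such that $a_{F,\rho+\delta}(n)\le a_{F',\rho}(n)$ for all large $n$.
\end{lemma}

\begin{proof}
Introduce {\sl large} obstacles, whose discs in $O$ have their radius increased by $\eps$. A union of equal discs has locally bounded perimeter. So making all obstacles large increases $\varphi$ by at most $C\eps$. Fix $\eps$ so small that this is less than $F-F'$. Let $P(s,t)$ be the probability of $\cA_F(0,n)$ when ordinary and large obstacles have intensities $s$ and $t$. Then $P(s,0)=a_{F,s}(n)$ and $P(0,\rho)\le a_{F',\rho}(n)$.

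Let $V$ be the set of $x$ such that the event fails, but holds after an ordinary obstacle is added at $x$. Define $V^+$ in the same way with a large obstacle. Then $\partial_sP=\E|V|$ and $\partial_tP=\E|V^+|$, and $V^+$ contains the $\eps$-neighborhood of $V$. We claim that
\begin{equation}\label{eq:AG}
\E|V|\le C\,\E|V^+\setminus V|\qquad\text{for }s,t\in[\rho/4,2\rho].
\end{equation}

Suppose that $V$ meets the cell with center $z$. By \eqref{eq:void}, the obstacle $y$ nearest to $z$ lies within a bounded distance of $z$. Make $y$ large, and put $X=(V^+\setminus V)\cap B(z,C)$. There are two cases.

If the event now holds, the type of $y$ was pivotal. By the Mecke formula this case has probability at most $s\,\E|X|$.

Otherwise, in the new configuration $V$ still meets the cell and avoids $B(y,\eps)$. Let $x$ be a point of $\overline V$ nearest to $y$. Then $B(x,\eps)\cap B(y,|x-y|)$ lies in $X$ and has area at least $\eps^2/2$. Prescribing the type of $y$ changes probabilities by a bounded factor. So this case has probability at most $C\eps^{-2}\E|X|$. Summing over the cells proves \eqref{eq:AG}.

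Thus $P$ is nondecreasing in the direction $(-1-c,1)$ on $[\rho/4,2\rho]^2$, for some $c\in(0,1)$. With $\delta=c\rho/3$ we obtain
\[
P(\rho+\delta,0)\le P(\tfrac23\rho+\delta,\tfrac13\rho)\le P(\tfrac13\rho,\tfrac23\rho)\le P(0,\rho).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:decay}
If $F_c<F\le1$, then $a_F(n)\to0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:trade} and Theorem \ref{thm:upper}, $a_{F,\rho'}(n)\le1-c$ for large $n$ and all $\rho'\in[\rho,\rho+\delta]$. By \eqref{eq:sqrt}, with probability at least $c$ no barrier crosses a given large annulus of ratio $2$, in either direction. By independence, the probability that a barrier meets both $B(0,3)$ and $\partial B(0,n)$ is at most $Cn^{-\alpha}$, with $\alpha<1$.

Let $P_n(\rho')$ be the probability that a barrier in $[0,n]\times[0,5n]$ joins the two long sides. Then $P_n(\rho')\le1-c$ by \eqref{eq:sqrt}. The following algorithm decides this event. Choose an integer $j\in[0,n]$ uniformly, and let $X$ consist of the cells of the rectangle that meet the line $x_1=j$. Reveal $\Pi$ in the cells of $X$ and in their neighbors. Add a cell to $X$ if it meets a barrier that lies in $X$ and in the rectangle and meets the line. Repeat until no cell is added. At the end, every barrier in the rectangle that meets the line lies in $X$. Each cell is revealed with probability at most $Cn^{-\alpha}$.

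The inequality of \cite{OSSS} bounds the variance of an indicator on a product space by the largest revealment probability times the sum of the influences. Here the influence of a cell is the probability that resampling it changes the indicator. By the Poincar\'e inequality in each cell and the Margulis--Russo formula, this sum is at most $2\rho'P_n'(\rho')$. Hence $P_n'\ge cn^\alpha P_n$ on $[\rho,\rho+\delta]$, and $P_n(\rho)\le e^{-c\delta n^\alpha}$. Finally, $a_F(3n)\le CP_n(\rho)$ by a covering.
\end{proof}

\begin{theorem}[Ballistic motion]\label{thm:ballistic}
If $F>F_c$, then $\underline v(F)>0$.
\end{theorem}

\begin{proof}
By comparison we may assume $F\le1$. Choose $F'\in(F_c,F)$ and $\eps\in(0,1)$ with $(L+1)\eps\le F-F'$. Put $d_t=\min\{\dist(\cdot,U(t)),2\}$ and $\Omega^\eps(t)=\{d_t>\eps\}$.

\textit{Step 1: A stable set between two times.}
We claim that for each $n$ there is $t_n\ge n$ with the following property. For all $x$ and $t$ there is a closed set $\hat U$ that is $F'$-stable in $B(x,3n)$ and satisfies
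\[
\Omega^\eps(t)\subset\R^2\setminus\hat U\subset\Omega^\eps(t+t_n).
\]
The functions $d_s$ are bounded, $1$-Lipschitz and nondecreasing in $s$. An increase by $\eps/2$ at a point of $B(x,3n)$ raises their integral over $B(x,3n+1)$ by at least $c\eps^3$. So if $t_n$ is large, there is an interval $[s_0,s_0+1]\subset[t,t+t_n]$ during which $d_s$ changes by less than $\eps/2$ on $B(x,3n)$. Put $r(s)=\frac\eps2(1+s-s_0)$ and
\[
\hat U=\{y:\ d_s(y)\le r(s)\text{ for some }s\in[s_0,s_0+1]\}.
\]
The two inclusions are immediate.

Let a smooth curve $\gamma$ pass through $y\in\hat U\cap B(x,3n)$ and have $\hat U$ on its left near $y$. Write $y=y'+r(s)e$ with $y'\in U(s)$ and $|e|\le1$. We have $s>s_0$, since otherwise $d_{s_0+1}(y)<\eps$ and $y$ would be interior to $\hat U$. For $s'\le s$, the curves $\gamma-r(s')e$ have $U(s')$ on their left near $y'$, and they move at speed at most $\eps/2$. Lemma \ref{lem:flow}(c) gives $\kappa+F\le\varphi(y')+\eps/2$. Hence $\kappa+F'\le\varphi(y)$, which proves the claim.

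\textit{Step 2: Propagation.}
Call a site $x\in\frac n2\Z^2$ {\sl open} if $\cA^-_{F'}(x,n)$ fails. Call it {\sl reached} at time $t$ if $\Omega^\eps(t)$ contains a continuum of diameter greater than $n$ that meets $B(x,n)$.

Let $x$ be open and reached at time $t$. By Corollary \ref{cor:sep}, no continuum in $\hat U$ joins opposite sides of the square of side $1.2n$ centered at $x$. So $\R^2\setminus\hat U$ contains a horizontal and a vertical crossing of this square. The four neighbors of $x$ are therefore reached at time $t+t_n$.

By Proposition \ref{prop:decay} and \cite{LSS}, for large $n$ the open sites dominate a Bernoulli percolation with parameter as close to $1$ as we wish. By comparison with oriented percolation, there is almost surely an infinite path of open sites that starts on the horizontal axis and goes up at every second step. Its first site is reached at time $0$. Hence $\underline v(F)\ge n/(4t_n)$.
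\end{proof}

\end{document}
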